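\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Sharpness of depinning in a Poisson field of obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the quenched Edwards--Wilkinson and quenched KPZ equations on $\R^d$, with Poisson obstacles, have a sharp depinning transition in every dimension. One monotone curve in the plane of obstacle intensity and driving force separates the interfaces which stop from those which move at positive speed.

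The proof shares some tools with Bou-Rabee's approach to the random Abelian sandpile. We locate the threshold by asking whether supersolutions can bend, with a sharp threshold inequality in place of the subadditive ergodic theorem.
\end{abstract}

\maketitle

\section{Introduction}

An elastic interface in a disordered medium stops when it is pushed gently and slides when it is pushed hard \cite{Kardar}. The standard model describes the interface as the graph of a function $u:\R^d\times[0,\infty)\to\R$ which solves
\begin{equation}\label{eq:main}
\partial_t u=\Delta u+\lambda|\nabla u|^2+F-f^+(x,u),\qquad u(\cdot,0)=0 .
\end{equation}
Here $F\geq0$ is the {\it force} and $f^+\geq 0$ is a random field of {\it obstacles} above the initial plane. This is the quenched Edwards--Wilkinson equation when $\lambda=0$ and the quenched KPZ equation otherwise. The interface is {\it pinned} if $u(x,t)$ stays bounded as $t\to\infty$ and {\it ballistic} if it grows linearly. Is there a range of forces for which it does neither?

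In periodic media, N. Dirr and N. K. Yip showed that there is a single threshold \cite{DY}. In random media, results for $\lambda=0$ cover the two extremes. N. Dirr, P. Dondl, and M. Scheutzow proved that Poisson obstacles pin at small force \cite{DDS}. At large force, for $d=1$ and obstacles on a lattice, J. Coville, N. Dirr, and S. Luckhaus ruled out pinning \cite{CDL}, and Dondl and Scheutzow proved that the mean speed is positive \cite{DS12}. The latter authors extended this to a discretized equation in all dimensions, and found a dependent medium in which the interface is neither pinned nor ballistic \cite{DS17}. The work closest to ours is that of T. Bodineau and A. Teixeira \cite{BT}. They gave a finite-size criterion for positive speed and verified it down to the pinning threshold for a class of Lipschitz lattice interfaces. They left other models, in particular those with unbounded gradients, as an open problem. J. Fischer and J. Ingmanns have recently obtained homogenization and a ballisticity criterion for curvature flow \cite{FI1,FI2}; the second paper reviews what is known about the two thresholds. To our knowledge, their equality has not been proved for \eqref{eq:main} in any dimension.

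For a concrete example, scatter points with intensity $\rho$ above height one in $\R^{d+1}$ and center a round bump at each. Where bumps overlap we either add them, as in \cite{DDS}, or take the largest. We call these the {\it additive} and {\it maximum} models. More generally, the bumps may have random shapes and bounded random strengths, provided they are symmetric about the vertical axis; see Section \ref{sec:assumptions}.

\begin{theorem}\label{thm:main}
Let $d\geq1$ and $\lambda\geq0$. In both models there is a nondecreasing function $F_c:(0,\infty)\to(0,\infty)$, with right limits $F_c(\rho+)$, for which the following hold.
\begin{enumerate}
\item If $F<F_c(\rho)$, then almost surely $u(\cdot,t)$ increases to a time-independent solution $u_\infty\in C^2(\R^d)$, and for all $x$ and $y>0$,
\[
\P_\rho[u_\infty(x)>y]\leq Ce^{-c\sqrt y}.
\]
\item If $F>F_c(\rho+)$, then there is $v>0$ such that for all $t\geq1$,
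\begin{equation}\label{eq:ballistic}
\P_\rho\Big[\inf_{|x|\leq t}u(x,t)\leq vt\Big]\leq Ce^{-t^c}.
\end{equation}
In particular, almost surely $\liminf_{t\to\infty}u(x,t)/t\geq v$ for every $x$.
\item In the maximum model, $F_c$ is continuous.
\end{enumerate}
\end{theorem}

The pinning and ballistic thresholds therefore agree at every intensity in the maximum model, and at all but countably many intensities in the additive model. We do not know how to remove this exceptional set. The case $\lambda<0$ is elementary and is treated in Section \ref{sec:conclusion}.

A related argument is A. Bou-Rabee's proof that the random Abelian sandpile converges \cite{BR}, which builds on the work of S. Armstrong and C. Smart \cite{AS}. There, the effective equation is found by perturbing least supersolutions with parabolas and measuring how far they can bend. A bound on the Laplacian supplies the regularity. Physicists have long viewed a pinned interface as a sandpile odometer \cite{PB}, and we too use least supersolutions and a bound on the Laplacian.

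Here, however, $f^+$ depends on the height. Raising or tilting a surface changes the medium it sees, so the subadditive ergodic theorem no longer applies as it does in \cite{BR}. Our proof rests on a sharp threshold inequality. This controls a supersolution only on a sparse net of points, and we fill the gaps by showing that steep surfaces feel only the mean of the obstacles.

\subsection{Outline of the paper}
Section \ref{sec:prelims} fixes the model and Section \ref{sec:interfaces} collects the comparison tools. Section \ref{sec:overview} describes the strategy and the sources of its ingredients. In Section \ref{sec:event} we introduce traps and show that traps which are not too rare produce flat supersolutions. In Section \ref{sec:critical} we define $F_c$ and show that flat supersolutions pin. Section \ref{sec:proof} proves the first two parts of the theorem and Section \ref{sec:continuity} the third. Section \ref{sec:conclusion} contains remarks and questions.

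\section{Preliminaries}\label{sec:prelims}

\subsection{Notation and Conventions}
Points of $\R^{d+1}$ are written $z=(x,y)$, with $x\in\R^d$ horizontal and $y$ vertical. The open ball in $\R^d$ is $B_r(x)$, and $B_r=B_r(0)$. A point is {\it over} $U\subset\R^d$ if it lies in $U\times\R$. We write
\[
\cL w=\Delta w+\lambda|\nabla w|^2
\]
and assume $\lambda\geq0$ until Section \ref{sec:conclusion}. Since $\Delta e^{\lambda w}=\lambda e^{\lambda w}\cL w$, all our equations are semilinear after a change of unknown. We use their classical theory freely: existence, comparison on bounded domains, and interior estimates.

To a large length $L$ we always attach the three numbers
\[
K=\exp\big((\log L)^{1/4}\big),\qquad H=L/K^2,\qquad \theta=\exp\big(-(\log L)^{1/2}\big).
\]
Every power of $\log L$ is $o(K)$, every power of $K$ is $o(1/\theta)$, and every power of $1/\theta$ is $o(L)$. Constants $C,c>0$ may depend on the model and on the forces, intensities, and tolerances $\delta$ being considered. They do not depend on a slope $p$, and they depend on $L$ only after we have fixed it.

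\subsection{Assumptions}\label{sec:assumptions}
Let $\varphi:\R^{d+1}\times[0,1]\to[0,\infty)$ be Lipschitz, with $M:=\max\varphi>0$. We assume
\begin{align*}
&\mbox{Compact support: }\varphi(z,\alpha)=0\mbox{ for }|z|\geq1,\\
&\mbox{Symmetry: }\varphi((x,y),\alpha)\mbox{ depends on $x$ only through }|x|.
\end{align*}
Under $\P_\rho$, let $\Pi$ be a Poisson process of intensity $\rho$ on $\R^{d+1}\times[0,1]$. The additive and maximum models are
\[
f(z)=\sum_{(z',\alpha)\in\Pi}\varphi(z-z',\alpha)\qquad\mbox{and}\qquad f(z)=\max_{(z',\alpha)\in\Pi}\varphi(z-z',\alpha).
\]
Following \cite{DDS}, $f^+$ is built in the same way from the points of height at least one. Thus $f^+\leq f$, with $f^+=0$ for $y\leq0$ and $f^+=f$ for $y\geq2$. Put
\[
\bar f(\rho)=\E_\rho f(0),\qquad F_0(\rho)=\begin{cases}\bar f(\rho)&\mbox{if }\lambda=0,\\0&\mbox{if }\lambda>0.\end{cases}
\]

Let $N(z)$ be one plus the number of obstacle centers within distance $3$ of $z$. Within distance $2$ of $z$, both $f$ and its Lipschitz constant are at most $CN(z)$. The supremum of $N$ over a unit cube exceeds $n$ with probability at most $Ce^{-n}$. Hence the event
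\[
\cG_L=\{N(z)\leq K+\log^2(2+|z|)\mbox{ for all }z\in\R^{d+1}\}
\]
has probability at least $1-Ce^{-K}$. On $\cG_L$, for $L$ large, $N(z)\leq2K$ whenever $|z|\leq L^4$.

Some events below assert the existence of a $C^2$ function satisfying certain inequalities. These are projections of Borel sets, so they are measurable for the completed $\sigma$-algebra.

\section{Interfaces}\label{sec:interfaces}

The solutions of \eqref{eq:main} in $B_n$ with zero boundary values lie between $0$ and $Ft$ and increase in $t$ and $n$. We take $u$ to be their limit. It is a classical solution with $\partial_tu\geq0$.

A continuous function $b$ on an open set $U$ is an {\it $F$-barrier} if each $x\in U$ has a neighborhood carrying a $C^2$ function $\zeta\geq b$ with
\[
\zeta(x)=b(x)\qquad\mbox{and}\qquad\cL\zeta(x)+F\leq f(x,b(x)).
\]
A finite minimum of barriers is a barrier. A barrier remains one if the force is lowered or obstacles are added.

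Given a ball $B$ and an affine function $\ell$, let $f_\ell(x,y)=\min\{1,(y-\ell(x))_+\}f(x,y)$. The {\it flow from $\ell$ in $B$} is the solution of
\[
\partial_tw=\cL w+F-f_\ell(x,w)\mbox{ in }B\times(0,\infty),\qquad w=\ell\mbox{ on the parabolic boundary}.
\]
It plays the part of the odometer, and the next statement is its least action principle.

\begin{prop}\label{prop:least}
The flow satisfies $w\geq\ell$ and $\partial_tw\geq0$. Moreover:
\begin{enumerate}
\item If $b\geq\ell+1$ is an $F$-barrier near $\bar B$, then $w\leq b$.
\item If $u(\cdot,t_0)\geq\ell+1$ on $\bar B$, then $w(\cdot,t)\leq u(\cdot,t_0+t)$.
\item If $w$ is bounded, it increases to $w_\infty\in C^2(B)$ with $-F\leq\cL w_\infty\leq f(x,w_\infty)-F$.
\item If $b\geq2$ is an $F$-barrier on $\R^d$, then $u\leq b$, and $u$ increases to a time-independent classical solution.
\end{enumerate}
\end{prop}

\begin{proof}
The plane $\ell$ is a subsolution and $\ell+(F+\lambda|\nabla\ell|^2)t$ is a supersolution. So $w$ exists for all time and $w\geq\ell$. Comparing $w$ with its time translates gives monotonicity. Since $f_\ell=f\geq f^+$ above $\ell+1$, both $b$ and $u(\cdot,t_0+\cdot)$ are supersolutions, which gives (1) and (2). By interior estimates, a locally bounded monotone solution converges to a time-independent one, which gives (3). For (4), compare $b$ with the solutions in $B_n$.
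\end{proof}

A flow which stops at one point stays at polynomial height everywhere.

\begin{lemma}\label{lem:height}
Fix $F$, let $L$ be large, and let $w$ be the flow from $p\cdot x$ in $B_L$, where $|p|\leq K$. On $\cG_L$, if $\sup_tw(x_0,t)\leq L^2$ for some $x_0\in B_{L/2}$, then $w\leq L^3$.
\end{lemma}

\begin{proof}
If $\lambda=0$, compare with $p\cdot x+F(L^2-|x|^2)/(2d)$. Suppose $\lambda>0$. Fix $t$, and put $Y=\max w(\cdot,t+L^2)\geq0$ and $W=e^{\lambda w}$. Up to time $t+L^2$,
\[
-\lambda AW\leq\partial_tW-\Delta W\leq\lambda FW,\qquad A:=C\big(K+\log^2(L^2+Y)\big).
\]
Let $k(x,x')$ be the Dirichlet heat kernel of $B_L$ at time $L^2$. It is comparable to $L^{-d-2}(L-|x|)(L-|x'|)$ \cite{Davies}, so $k(x,x')\leq Ck(x_0,x')$. With $I=\int k(x_0,x')W(x',t)\,dx'$, the maximum principle gives
\[
e^{\lambda Y}\leq e^{\lambda FL^2}\big(e^{\lambda KL}+CI\big)\qquad\mbox{and}\qquad e^{-\lambda AL^2}I\leq W(x_0,t+L^2)\leq e^{\lambda L^2}.
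\]
Hence $Y\leq CL^2(K+\log^2(L^2+Y))$, which forces $Y\leq L^3$.
\end{proof}

We will assemble global barriers from local ones which bend upwards, much as in \cite{DDS}. Given $r,\eta>0$ and a continuous $\Psi:\R^d\to\R$, define for $(k,j)\in\Z^d\times\Z$
\begin{equation}\label{eq:bowl}
x_k=\frac{r}{4\sqrt d}\,k,\qquad h_{k,j}(x)=\Psi(x)+j\eta+16d\eta\,\frac{|x-x_k|^2}{r^2}.
\end{equation}
Call $\Lambda:\Z^d\to\Z$ {\it Lipschitz} if $|\Lambda(k)-\Lambda(k')|\leq|k-k'|_1$.

\begin{lemma}\label{lem:glue}
Let $\Lambda\geq0$ be Lipschitz. Suppose that for each $k$ there is an $F$-barrier $b_k$ in $B_r(x_k)$ with $h_{k,\Lambda(k)}\leq b_k\leq h_{k,\Lambda(k)}+\eta$. Then there is an $F$-barrier $b\geq\Psi$ on $\R^d$ with $b(0)\leq\Psi(0)+(\Lambda(0)+1)\eta$.
\end{lemma}

\begin{proof}
Let $b(x)=\min\{b_k(x):|x-x_k|\leq r/2\}$. If $|x-x_k|=r/2$, choose $k'$ with $|x-x_{k'}|\leq r/8$. Then $|k-k'|_1\leq5d/2$, so
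\[
b_{k'}(x)\leq\Psi(x)+\big(\Lambda(k)+\tfrac{5d}2+\tfrac d4+1\big)\eta<\Psi(x)+(\Lambda(k)+4d)\eta\leq b_k(x).
\]
Thus near any point $x$, the function $b$ is the minimum of the finitely many $b_k$ with $|x-x_k|<r/2$.
\end{proof}

The function $\Lambda$ comes from Lipschitz percolation \cite{DDGHS}, which extends to finitely dependent sites by the domination theorem of \cite{LSS}.

\begin{prop}[\cite{DDGHS,LSS}]\label{prop:lip}
For every $D$ there are $q_0,C,c>0$, depending only on $d$ and $D$, with the following property. Suppose each site of $\Z^d\times\Z$ is open with probability at least $1-q_0$, and sets of sites at distance more than $D$ are independent. Then almost surely, for each $n$, there is a lowest Lipschitz $\Lambda_n>n$ such that every site $(k,\Lambda_n(k))$ is open. Moreover $\P[\Lambda_n(0)>n+m]\leq Ce^{-cm}$.
\end{prop}

\section{Method overview}\label{sec:overview}

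In \cite{BR}, bending is measured by the set of slopes of planes which touch a perturbed solution, and the Harnack inequality controls the solution near a point of contact. We use the Harnack inequality in a similar way. A {\it trap} is a supersolution which lies above a plane and nearly touches it. The proof has three steps.
\begin{enumerate}
\item If traps are not too rare, then after a slight increase of $\rho$ they occur near every point of a net. The least supersolution then lies in a thin slab.
\item A thin slab can be bent by a parabola at negligible cost in force. Bent slabs glue to a global barrier. Hence traps are rare above $F_c$, whatever their slope.
\item If traps are rare, most paraboloids which touch the interface from below rise by a fixed amount in a fixed time. Counting their vertices gives linear growth.
\end{enumerate}

The first step rests on Talagrand's inequality \cite{Tal} and on the principle of Friedgut and Kalai that symmetry forces a sharp threshold \cite{FK}. We create approximate symmetry by taking a union of translates, a relative of the averaging trick of Benjamini, Kalai, and Schramm \cite{BKS}. Discretizing a Poisson process in order to use such inequalities goes back to Bollob\'as and Riordan \cite{BoRi}. Steep surfaces are handled with Evans's perturbed test functions \cite{Evans}.

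The second step uses an approximate form of what physicists call statistical tilt symmetry. A shear preserves the Poisson process but distorts the obstacles, so only tiny changes of slope are allowed. Planes of different slopes may therefore be pinned at different forces. We get around this by arranging slabs of one steepness into a funnel, which also stops a horizontal interface.

The third step is an Alexandroff--Bakelman--Pucci argument, phrased with sliding paraboloids as in \cite{Savin}. The count of paths in it is similar to those of \cite{CDL,DS12}.

\section{A monotone event}\label{sec:event}

\subsection{The definition of a trap}
Let $|p|\leq K$ and let $w$ be the flow from $p\cdot x$ in $B_L$ at force $F$. The trap event is
\begin{equation}\label{eq:trap}
\cT_F(L,p)=\bigcap_{T>0}\Big\{\min_{|x|\leq L/K^4}\big(w(x,T)-p\cdot x\big)\leq H\Big\}.
\end{equation}
The events in braces decrease with $T$ and depend only on the points over $B_{L+1}$. By compactness, on $\cT_F(L,p)$ one point $x_0$ works for all $T$.

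The slab event $\cS_F(L,p)$ is the event that there is an $F$-barrier $b\in C^2(B_{L/8})$ with
\[
p\cdot x\leq b\leq p\cdot x+C_1H\qquad\mbox{and}\qquad\lambda|\nabla b|\leq K.
\]
The constant $C_1\geq3$ depends only on $d$ and is chosen in Lemma \ref{lem:flat}.

\subsection{A sharp threshold}
Let $P_q$ be the law of independent Bernoulli variables $\omega_i$ of mean $q\leq1/2$. For an increasing event $E$ which depends on finitely many of them, the probability that $i$ is pivotal is
\[
I_i(E)=\frac{\operatorname{Cov}(1_E,\omega_i)}{q(1-q)}.
\]

\begin{prop}[Corollary 1.2 in \cite{Tal}, with Russo's formula]\label{prop:tal}
There is a universal $c>0$ such that, if $0<P_q[E]<1$,
\[
q\,\frac{d}{dq}\log\frac{P_q[E]}{1-P_q[E]}\geq c\,\frac{\log(1/\max_iI_i(E))}{\log(2/q)}.
\]
\end{prop}

\begin{lemma}\label{lem:sharp}
Fix $F\geq0$, $\delta>0$, and $\rho<\rho'$. Let $L$ be large and $|p|\leq K$, and suppose $\P_\rho[\cT_F(L,p)]\geq\theta$. Then, with $\P_{\rho'}$-probability at least $1-2\theta$, there are an $(F-2\delta)$-barrier $b\in C^2(B_L)$ and a point $|x_0|\leq L/K^4$ with
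\[
p\cdot x+1\leq b\leq2L^3\qquad\mbox{and}\qquad b(x_0)\leq p\cdot x_0+2H.
\]
\end{lemma}

\begin{proof}
{\it Step 1.} We discretize. Let $n=\lceil K^2\rceil$ and divide $\R^{d+1}\times[0,1]$ into cubic cells of side $1/n$ and volume $V=n^{-d-2}$. On $\cG_L$, moving every point of $\Pi$ to the center of its cell changes $f$ by at most $C/K\leq\delta$ in the region $|z|\leq L^4$.

Give each cell $n$ Bernoulli variables. Let $f_\omega$ be the field with one obstacle at the center of a cell for each of its variables which equals one. Fix $\rho_1\in(\rho,\rho')$ and put
\[
q_1=\rho_1V/n,\qquad q_2=1-e^{-\rho'V/n}.
\]
Then $q_2/q_1\to\rho'/\rho_1>1$. A $\mathrm{Poisson}(\rho'V)$ variable dominates a $\mathrm{Binomial}(n,q_2)$ variable. In the other direction, for $1\leq k\leq\lceil2K\rceil$ and $L$ large,
\[
\P[\mathrm{Binomial}(n,q_1)\geq k]\geq\frac{((1-k/n)\rho_1V)^k}{k!}(1-\rho_1V)\geq\frac{(\rho V)^k}{k!}\geq\P[\mathrm{Poisson}(\rho V)\geq k].
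\]
So $\mathrm{Binomial}(n,q_1)$ dominates $\mathrm{Poisson}(\rho V)$ truncated at $\lceil 2K\rceil$.

For $j\in\Z$, let $A_j$ be the event that $f_\omega$ has an $(F-\delta)$-barrier $b\in C^2(B_L)$ with $p\cdot x\leq b-j\leq L^3$ and $b(x_0)-j\leq p\cdot x_0+H$ for some $|x_0|\leq L/K^4$. These events are increasing, depend on finitely many variables, and are vertical translates of each other. On $\cT_F(L,p)\cap\cG_L$, Lemma \ref{lem:height} and Proposition \ref{prop:least} show that the limit of the flow is an $F$-barrier for $f$ obeying the bounds in $A_0$. The truncation has no effect near its graph. Therefore $P_{q_1}[A_0]\geq\theta/2$.

{\it Step 2.} We show that a union of translates has small influences. Let $m=\lfloor\sqrt L\rfloor$ and
\[
E=A_1\cup\dots\cup A_m,\qquad E'=A_2\cup\dots\cup A_{m+1}.
\]
Fix $q\in[q_1,q_2]$, so that $q\geq K^{-C}$. The events $A_j\setminus(A_{j+1}\cup\dots\cup A_{j+m})$, $1\leq j\leq m$, are disjoint, and each has the probability of $E\setminus E'$. Since $P_q[E]=P_q[E']$, it follows that $P_q[E\triangle E']\leq2/m$. If $i^+$ denotes the variable one unit above $i$, then $I_{i^+}(E')=I_i(E)$, and so
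\[
|I_{i^+}(E)-I_i(E)|\leq\frac{2}{mq(1-q)}\leq\frac{K^C}{m}.
\]
Let $I=\max_iI_i(E)$. At least $mIK^{-C}$ variables have influence at least $I/2$. By Bessel's inequality, $\sum_iI_i(E)^2\leq1/(q(1-q))\leq K^C$. Hence $I^3\leq K^C/m$, and $I\leq L^{-1/7}$ for $L$ large.

{\it Step 3.} Integrate Proposition \ref{prop:tal} from $q_1$ to $q_2$. Unless $E$ is certain, the logarithm of its odds increases by at least $c\log L/\log K=c(\log L)^{3/4}$. This is much larger than $\log(1/\theta)$, so $P_{q_2}[E]\geq1-\theta$. We may couple $P_{q_2}$ with $\P_{\rho'}$ so that, on $\cG_L$, $f_\omega\leq f+\delta$ for $|z|\leq L^4$. As $m\leq H$, the barrier given by $E$ has the required properties.
\end{proof}

\subsection{Steep surfaces}
If $\lambda>0$, the gradient term drives a steep surface forward. If $\lambda=0$, a steep surface meets so many obstacles over a unit ball that only their mean matters.

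Call $z=(x,y)$ {\it $n$-defective} if
\[
N(z)>n^{1/5}\qquad\mbox{or}\qquad\Big|\frac1n\int_0^nf(x,y+s)\,ds-\bar f\Big|>n^{-1/4}.
\]
For $\kappa\geq1$, let $\cD_\kappa$ be the set of points which, for some integer $n\geq\lfloor\sqrt\kappa\rfloor$, are within horizontal distance $2$ and vertical distance $10n^2$ of an $n$-defective point. The part of $\cD_\kappa$ over $x$ depends only on the points of $\Pi$ over $B_6(x)$.

The integrals of $f$ over successive vertical unit segments are $2$-dependent and have exponential moments. By Bernstein's inequality, the average above deviates by $n^{-1/4}/2$ at a given $z$ with probability at most $Ce^{-c\sqrt n}$. Outside an event of probability $Cne^{-n^{1/5}}$, we have $N\leq n^{1/5}$ on all the segments starting in a given unit cube, so the average is $Cn^{1/5}$-Lipschitz there. A union bound over a net of mesh $1/n$ shows that the cube contains an $n$-defective point with probability at most $Ce^{-n^{1/6}}$. Summing over $n$, for bounded $S\subset\R^{d+1}$,
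\begin{equation}\label{eq:defect}
\P_\rho[\cD_\kappa\cap S\neq\emptyset]\leq C(1+\diam S)^{d+1}e^{-\kappa^{1/13}}.
\end{equation}

Let $\chi=1_{B_1}/|B_1|$, and let $\Gamma\in W^{1,1}(\R^d)$ be the radial function supported in $\bar B_1$ whose Laplacian is the Dirac mass at $0$ minus $\chi$. For continuous $h:\R^d\to\R$, define the corrected function
\[
[h]=\begin{cases}h+\Gamma*\big(f(\cdot,h)-\bar f\big)&\mbox{if }\lambda=0,\\h&\mbox{if }\lambda>0.\end{cases}
\]
Note that $[h+s](x)$ is continuous in $(x,s)$. We say that $h$ is {\it $\kappa$-steep} at $x$ if it is $C^2$ with $|D^2h|\leq1$ in $B_2(x)$, if $|\nabla h(x)|\geq\kappa$, and if $(x,h(x))\notin\cD_\kappa$.

\begin{lemma}\label{lem:steep}
Fix $\rho$ and $\delta>0$, and let $\kappa$ be large. If $h$ is $\kappa$-steep at $x$, then $[h]$ is $C^2$ near $x$, and at $x$,
\begin{equation}\label{eq:steep}
|[h]-h|\leq1,\qquad\cL[h]-f(x,[h])\geq\Delta h-F_0-\delta .
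\end{equation}
If $\lambda=0$, then also $\cL[h]-f(x,[h])\leq\Delta h-F_0+\delta$. If $h+s$ is $\kappa$-steep at $x$ for all $s$ in an interval, then $s\mapsto[h+s](x)$ is $2$-Lipschitz on that interval.
\end{lemma}

\begin{proof}
Write $\nabla h(x)=\sigma e$ with $\sigma\geq\kappa$ and $|e|=1$, and let $n=\lfloor\sqrt\sigma\rfloor$. On $B_2(x)$ we have $|h-h(x)|\leq2\sigma+2\leq10n^2$. So no point of the graph over $B_2(x)$ is $n$-defective. Within distance $2$ of this graph, $f$ and its Lipschitz constant are at most $Cn^{1/5}$. If $\lambda>0$ we are done, since $\lambda\sigma^2\geq Cn^{1/5}$.

Let $\lambda=0$ and $g=f(\cdot,h)-\bar f$. Then $\Delta[h]=\Delta h+g-\chi*g$. As $g$ is Lipschitz in $B_2(x)$, the function $[h]$ is $C^2$ near $x$. Put $\tau=n/\sigma\leq1/n$ and
\[
\bar g(x')=\frac1\tau\int_0^\tau g(x'+te)\,dt,\qquad x'\in B_1(x).
\]
For $0\leq t\leq\tau$, the point of the graph over $x'+te$ is within $3\tau$ of $(x',h(x')+\sigma t)$. Hence $|\bar g|\leq n^{-1/4}+Cn^{-4/5}$. Both $\Gamma$ and $\chi$ have bounded variation. So replacing $g$ by $\bar g$ changes $\Gamma*g(x)$ and $\chi*g(x)$ by at most $C\tau n^{1/5}$, and both are $O(n^{-1/4})$. Consequently, at $x$,
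\[
\big|\Delta[h]-f(x,[h])-\Delta h+\bar f\big|\leq|\chi*g|+Cn^{1/5}|\Gamma*g|\leq Cn^{-1/20}\leq\delta.
\]

For the last claim, suppose first that $f$ is smooth. In $B_1(x)$,
\[
(\partial_yf)(\cdot,h+s)=\frac{\partial_e\big(f(\cdot,h+s)\big)-(\partial_ef)(\cdot,h+s)}{\partial_eh},\qquad\partial_eh\geq\sigma-1 .
\]
Convolve with $\Gamma$ and integrate the first term by parts. This gives $|\partial_s[h+s](x)-1|\leq Cn^{1/5}/\sigma\leq1$. Only the bounds on $f$ and its Lipschitz constant were used, so the general case follows by mollifying $f$.
\end{proof}

\subsection{From traps to slabs}

\begin{lemma}\label{lem:flat}
Fix $\rho<\rho'$, $\delta>0$, and $F\geq F_0(\rho')+5\delta$. Suppose that $\P_\rho[\cT_F(L,p)]\geq\theta$ along a sequence of pairs $(L,p)$ with $L\to\infty$ and $|p|\leq K$. Then $\P_{\rho'}[\cS_{F-2\delta}(L,p)]\to1$ along this sequence.
\end{lemma}

\begin{proof}
Work under $\P_{\rho'}$ and write $\ell=p\cdot x$. Choose $CK^{4d}$ points $x_i\in B_{L/8}$ which are $L/K^4$-dense in that ball. Apply Lemma \ref{lem:sharp} after translating by each $(x_i,\ell(x_i))$. Since $K^{4d}\theta\to0$, with probability tending to one all the resulting barriers exist. By \eqref{eq:defect}, we may also assume that $\cG_L$ holds and that $\cD_K$ misses $B_L\times[-L^2,L^2]$.

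The minimum of these barriers is an $(F-2\delta)$-barrier in $B_{3L/4}$ lying between $\ell+1$ and $3L^3$. By Proposition \ref{prop:least}, the flow from $\ell$ in $B_{L/2}$ at force $F-2\delta$ stays below it. The limit $b$ of this flow is a $C^2$ barrier with $b\geq\ell$ and $|\cL b|\leq CK$. For each $x_*\in B_{L/8}$ there is $x_0$ with
\begin{equation}\label{eq:near}
|x_0-x_*|\leq2L/K^4\qquad\mbox{and}\qquad(b-\ell)(x_0)\leq2H.
\end{equation}
We claim that $b$ realizes the slab event.

Suppose $\lambda>0$. Then $W=e^{\lambda b}$ satisfies $|\Delta W|\leq CKW$. The Harnack inequality and the gradient estimate \cite{GT}, on balls of radius $K^{-1/2}$, give $|\nabla b|\leq C\sqrt K$ in $B_{L/4}$. Thus $\lambda|\nabla b|\leq K$, and \eqref{eq:near} gives $(b-\ell)(x_*)\leq3H$.

Suppose $\lambda=0$ and $(b-\ell)(x_*)>C_1H$. The function $b-\ell$ is nonnegative and its Laplacian is bounded by $CK$. By the Harnack inequality,
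\[
b-\ell\geq c_dC_1H-CK^5\geq5H\qquad\mbox{on }\bar B_{K^2}(x_*),
\]
where we choose $C_1=\max\{3,6/c_d\}$. We spread this bound with the cone
\[
h(x)=\ell(x)+4H-2K|x-x_*|.
\]
On the annulus $K^2\leq|x-x_*|\leq L/4$, each $h-s$ with $0\leq s\leq5H$ is $K$-steep, and $\Delta h\geq-\delta$. We have $[h-s]<b$ on both boundary spheres for all such $s$, and on the whole annulus when $s=5H$. Now decrease $s$. At a first point of contact, Lemma \ref{lem:steep} would give
\[
-F_0(\rho')-2\delta\leq\Delta[h-s]-f(x,[h-s])\leq\Delta b-f(x,b)\leq-F+2\delta,
\]
which is false. So $b\geq h-1$ on the annulus. Whether or not $x_0$ lies in it, $(b-\ell)(x_0)\geq4H-4H/K-1$. This contradicts \eqref{eq:near}.
\end{proof}

\section{The critical force}\label{sec:critical}

\subsection{Finding the critical force}
Say that $F\geq0$ is {\it pinning} at intensity $\rho$ if there are $C,c>0$ such that, for every $y>0$, outside an event of $\P_\rho$-probability at most $Ce^{-c\sqrt y}$ there is an $F$-barrier $b\geq2$ on $\R^d$ with $b(0)\leq y$. Zero is pinning. The property persists if $F$ is decreased or $\rho$ is increased. Hence
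\[
F_c(\rho):=\sup\{F\geq0:F\mbox{ is pinning at intensity }\rho\}
\]
is nondecreasing. We show that likely slabs, of any slope, imply pinning.

\begin{prop}\label{prop:pin}
Fix $F$ and $\rho<\rho'$. If $\P_\rho[\cS_F(L,p)]\to1$ along a sequence of pairs with $L\to\infty$ and $|p|\leq K$, then $F_c(\rho')\geq F$.
\end{prop}

\begin{proof}
Fix $0<\delta<F$. Realize $\P_{\rho'}$ as the union of independent Poisson processes $\Pi_1$ and $\Pi_2$ of intensities $\rho$ and $\rho'-\rho$. In \eqref{eq:bowl} take $r=L/8$, $\eta=C_1H$, and the funnel
\[
\Psi(x)=2+|p|\sqrt{K^6L^2+|x|^2}.
\]
Then $|\nabla\Psi|\leq|p|$ and $|D^2\Psi|\leq K^{-2}/L$. For $k\neq0$ put $p_k=|p|x_k/|x_k|$. All but finitely many $k\neq 0$ satisfy $|\nabla\Psi(x_k)-p_k|\leq K^{-2}$. The remaining indices, including $0$, form the {\it tip}.

{\it Step 1.} We bend slabs along the wall of the funnel. Let $k$ be outside the tip. Call $(k,j)$ open if $\Pi_1$ has an $(F-\delta)$-barrier in $C^2(B_r(x_k))$ between $h_{k,j}$ and $h_{k,j}+\eta$. Let $\ell(x)=p_k\cdot(x-x_k)$ and $\psi=h_{k,j}-\ell$, so that
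\[
|\nabla\psi|+|\Delta\psi|\leq CK^{-2}\qquad\mbox{in }B_{r+1}(x_k).
\]
By translation and rotation invariance, with probability at least $\P_\rho[\cS_F(L,p)\cap\cG_L]$ the process $\Pi_1$ has an $F$-barrier $b\in C^2(B_r(x_k))$ with $\ell\leq b\leq\ell+\eta$, with $\lambda|\nabla b|\leq K$, and with $N\leq2K$ on its graph.

Apply the shear $\Phi(x,y)=(x,y+\psi(x))$ to the graph and to the obstacle centers. Let $z$ be on the graph. The position relative to $z$ of any center within distance one changes by at most $CK^{-2}$. Therefore
\[
f_{\Phi\Pi_1}(\Phi z)\geq f_{\Pi_1}(z)-C/K,\qquad\cL(b+\psi)\leq\cL b+C/K,
\]
where the subscript indicates the set of obstacles. For $L$ large, $b+\psi$ is thus an $(F-\delta)$-barrier for $\Phi\Pi_1$. Since $\Phi$ preserves volume, $\Phi\Pi_1$ has the law of $\Pi_1$. So $(k,j)$ is open with probability tending to one, uniformly in $k$ and $j$.

Declare $(k,j)$ open whenever $k$ is in the tip. As $1+|p|\leq\eta$, the state of any site $(k,j)$ depends only on the centers $(x,y)$ with
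\[
|x-x_k|\leq r+1,\qquad(j-1)\eta\leq y-\Psi(x)\leq(j+16d+2)\eta.
\]
The range of dependence is therefore bounded in terms of $d$, and Proposition \ref{prop:lip} applies for $L$ large.

{\it Step 2.} We show that a dense cluster of obstacles can hold the tip. For all $k$ and $j$ we have $\cL h_{k,j}\leq\lambda|p|^2+C/K$ in $B_r(x_k)$. So, for $L$ large, $h_{k,j}$ is itself an $(F-\delta)$-barrier provided that on its graph
\[
f\geq M':=\lambda|p|^2+F-\delta/2 .
\]
We claim that on any bounded set, $f_{\Pi_2}\geq M'$ with positive probability. This is clear in the additive model. In the maximum model it suffices to show that $M'<M$. Take a function $b$ which realizes $\cS_F(L,p)$. The minimum of $b-p\cdot x+8\eta|x|^2/r^2$ over $\bar B_{r/2}$ is attained in the interior. There $|\nabla b-p|\leq CK^{-2}$ and $\Delta b\geq-CK^{-2}$, so $\lambda|p|^2+F\leq M+C/K$. This proves the claim for $L$ large.

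{\it Step 3.} Fix such an $L$ and $p$; constants may now depend on them. Let $S$ be the union of the graphs of $h_{k,j}$ over $B_r(x_k)$, for $k$ in the tip and $|j|\leq|k|_1$. This set is bounded. Let $m$ be a large integer. By Proposition \ref{prop:lip}, with probability at least $1-Cme^{-cm}$,
\[
2im<\Lambda_{2im}(0)\leq2im+m\qquad\mbox{for }i=1,\dots,m.
\]
Condition on $\Pi_1$ with this property. The $m$ sets $S+(0,\Lambda_{2im}(0)\eta)$ are more than distance $2$ apart. By Step 2 and independence, with probability at least $1-e^{-cm}$ we have $f_{\Pi_2}\geq M'$ on one of them. Apply Lemma \ref{lem:glue} to the corresponding $\Lambda=\Lambda_{2im}$, with $b_k=h_{k,\Lambda(k)}$ in the tip. We obtain an $(F-\delta)$-barrier $b\geq2$ on $\R^d$ with $b(0)\leq Cm^2$. Hence $F-\delta$ is pinning at intensity $\rho'$.
\end{proof}

\subsection{Basic properties of the critical force}

\begin{lemma}\label{lem:lower}
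For $\rho<\rho'$ we have $F_c(\rho')\geq F_0(\rho)$. Moreover, $F_c(\rho)>0$ for every $\rho$.
\end{lemma}

\begin{proof}
The first claim needs proof only if $\lambda=0$. Fix $\delta>0$ and take $|p|=K$. By \eqref{eq:defect}, with probability tending to one $h=p\cdot x+1$ is $K$-steep throughout $B_L$. By Lemma \ref{lem:steep}, $[h]$ then realizes $\cS_{F_0(\rho)-\delta}(L,p)$. Apply Proposition \ref{prop:pin} and let $\delta\to0$.

For positivity we adapt the construction of \cite{DDS}. Keep the obstacles with marks in a suitable interval and translate their centers by a fixed vector. This gives $c_0,r_0>0$ and a homogeneous Poisson process of points $(x'_i,y'_i)$ such that $f\geq c_0$ on each $B_{r_0}(x'_i)\times[y'_i-r_0,y'_i+r_0]$.

In \eqref{eq:bowl} take $\Psi=2$, $\eta=r_0/(32d+2)$, and $r$ large. Call $(k,j)$ open if each point of $B_r(x_k)$ is within distance $r^{1/(2d+4)}$ of some $x'_i$ with $|y'_i-2-j\eta|\leq r_0/2$. This has probability tending to one as $r\to\infty$, and the range of dependence stays bounded. The function
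\[
g(x)=(r_0^2/d)^{-d/2}-(r_0^2/d+|x|^2)^{-d/2}\geq0
\]
is bounded in $C^2$, increases with $|x|$, and satisfies $\Delta g\leq-c|x|^{-d-2}$ for $|x|\geq r_0$. At an open site put
\[
b=h_{k,j}+r^{-1}\min_ig(x-x'_i),
\]
where the minimum is over the $i$ with $|y'_i-2-j\eta|\leq r_0/2$. For $r$ large, $b$ lies between $h_{k,j}$ and $h_{k,j}+\eta$. If the nearest $x'_i$ is at distance at least $r_0$, the corresponding branch $\zeta$ of $b$ has $\cL\zeta\leq Cr^{-2}-cr^{-3/2}$. Otherwise $\cL\zeta\leq C/r$ and $f(x,b)\geq c_0$. So $b$ is an $r^{-2}$-barrier in $B_r(x_k)$. By Proposition \ref{prop:lip} and Lemma \ref{lem:glue}, $r^{-2}$ is pinning.
\end{proof}

\section{Proof of the Theorem}\label{sec:proof}

It remains to show that an interface which meets few traps is ballistic. One scale is enough.

\begin{prop}\label{prop:ballistic}
For $\rho,\delta>0$ there is $L_0$ with the following property. If $F\geq F_0(\rho)+4\delta$ and, for some $L\geq L_0$,
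\begin{equation}\label{eq:rare}
\sup_{|p|\leq K}\P_\rho[\cT_F(L,p)]\leq\theta,
\end{equation}
then \eqref{eq:ballistic} holds for some $v,c,C>0$.
\end{prop}

We prove this in the next two subsections. The conditions imposed on $L_0$ do not involve $F$.

\subsection{Lifting one paraboloid}
Put
\[
G=H/5,\qquad a=G/L^2,\qquad R=\frac K{2a}=\tfrac52K^3L .
\]
For $\xi\in\R^d$ and $m\in\Z$, consider the paraboloid
\[
P(x)=P_{\xi,m}(x)=mG-a|x-\xi|^2.
\]
Its slope at distance $R$ from $\xi$ is $K$. We define events $\cB_k(\xi,m)$, $k\geq0$, which could prevent it from rising.

Fix an $L/K^4$-dense set $X\subset\bar B_R$ with at most $CK^{7d}$ points. For $x'\in\xi+X$, let $\ell_{x'}$ be the tangent plane to $P$ at $x'$, lowered by $G+1$. Then
\begin{equation}\label{eq:tangent}
1\leq P-\ell_{x'}\leq G+1\qquad\mbox{on }\bar B_L(x').
\end{equation}
Let $\cB_0(\xi,m)$ be the event that, for some $x'\in\xi+X$, the flow from $\ell_{x'}$ in $B_L(x')$ at time $T$ is at most $\ell_{x'}+H$ at some point within $L/K^4$ of $x'$. The slopes of the $\ell_{x'}$ form a finite set which does not depend on $(\xi,m)$. By \eqref{eq:trap} and \eqref{eq:rare}, we can choose a deterministic $T$ so that
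\[
\P_\rho[\cB_0(\xi,m)]\leq CK^{7d}\theta\qquad\mbox{for all }(\xi,m).
\]

For $k\geq1$, let $\cB_k(\xi,m)$ be the event that $\cD_{2^{k-1}K}$ meets the set
\[
\{(x,P(x)+s):2^{k-1}R\leq|x-\xi|\leq2^kR,\ -2\leq s\leq2G\}.
\]
By \eqref{eq:defect},
\begin{equation}\label{eq:far}
\P_\rho[\cB_k(\xi,m)]\leq C(4^kL^2)^{d+1}\exp\big(-(2^{k-1}K)^{1/13}\big).
\end{equation}
For every $k\geq0$, the event $\cB_k(\xi,m)$ depends only on the points over $B_{2^{k+1}R}(\xi)$. If $L_0$ is large, then $2da\leq\delta$ and
\begin{equation}\label{eq:allk}
\P_\rho[\cB_k(\xi,m)]\leq(2^kK)^{-40(k+1)^2}\qquad\mbox{for all }k\geq0.
\end{equation}
Call $(\xi,m)$ {\it good} if none of the events $\cB_k(\xi,m)$ occurs, and put $T'=T+4(G+1)/\delta$.

\begin{lemma}\label{lem:lift}
If $(\xi,m)$ is good and $u(\cdot,t_0)\geq P_{\xi,m}$ on $\R^d$, then $u(\cdot,t_0+T')\geq P_{\xi,m+1}$ on $\R^d$.
\end{lemma}

\begin{proof}
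By \eqref{eq:tangent} and Proposition \ref{prop:least}, $u(\cdot,t_0+\cdot)$ dominates each of the flows used to define $\cB_0(\xi,m)$. So for $t\geq t_0+T$,
\begin{equation}\label{eq:cap}
u(\cdot,t)>P+H-G-1\geq P+3G\qquad\mbox{on }\bar B_R(\xi).
\end{equation}
For $|x-\xi|\geq R$ and $t_0+T\leq t\leq t_0+T'$, let
\[
Z(x,t)=[P+s(t)](x),\qquad s(t)=-2+\tfrac\delta2(t-t_0-T)\in[-2,2G].
\]
In the $k$th shell, $P+s(t)$ is $2^{k-1}K$-steep. By Lemma \ref{lem:steep}, $|Z-P-s|\leq1$ and $Z$ is $\delta$-Lipschitz in time.

We have $Z<u$ at the initial time, on $\partial B_R(\xi)$ by \eqref{eq:cap}, and for large $|x|$ because $u\geq0$. At a first point of contact we would have $\partial_tu\leq\delta$. On the other hand, by \eqref{eq:steep} and $f^+\leq f$,
\[
\partial_tu\geq\cL Z+F-f(x,Z)\geq F-2da-F_0-\delta\geq2\delta.
\]
So there is no contact, and $u(\cdot,t_0+T')\geq P+2G-1$ outside $B_R(\xi)$. Together with \eqref{eq:cap}, this proves the lemma.
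\end{proof}

\subsection{Counting vertices}
The interface selects which paraboloids touch it, and it might select bad ones. But the heights of their vertices are semiconcave, which leaves it too few choices.

Let $\xi_j=4Rje_1$ for $j\in\Z$, and let $D=2\lceil300K^6\rceil$. Let $J$ be a power of $4$. An integer sequence $(m_j)_{|j|\leq2J}$ is {\it admissible} if
\[
0\leq m_j\leq DJ^2\qquad\mbox{and}\qquad m_{j+1}+m_{j-1}-2m_j\leq D.
\]
For the rest of this subsection, $C$ and $c$ may depend on $L$ and $T'$, but not on $J$.

\begin{lemma}\label{lem:count}
With probability at least $1-Ce^{-J^c}$, every admissible sequence has at least $J/2$ indices $j\in[1,J]$ for which $(\xi_j,m_j)$ is good.
\end{lemma}

\begin{proof}
If $(m_j)$ is admissible, the integer sequence $g_j=m_j-Dj^2/2$ is concave and takes values in $[-2DJ^2,DJ^2]$. Its increments on $[1,J]$ are therefore at most $3DJ$ in absolute value.

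Suppose $2^k\leq\sqrt J$, and fix a residue class modulo $2^k$ in $[1,J]$. It has $n=J/2^k\geq\sqrt J$ elements. The restriction of $(m_j)$ to this class is determined by its first value and by the increments of $g$ along the class. These increments are nonincreasing integers of absolute value at most $3D4^kn$. So the number of possible restrictions is at most
\[
2DJ^2\binom{6D4^kn+n}{n}\leq2DJ^2(20D4^k)^n .
\]
For a fixed restriction, the $n$ events $\cB_k(\xi_j,m_j)$ are independent, since the balls $B_{2^{k+1}R}(\xi_j)$ are disjoint. By \eqref{eq:allk}, more than $n/(4(k+1)^2)$ of them occur with probability at most $2^n(2^kK)^{-10n}$. For $L_0$ large, $40D4^k(2^kK)^{-10}\leq1/2$. Summing over restrictions, classes, and $k$, the probability that this ever happens is at most $CJ^32^{-\sqrt J}$.

By \eqref{eq:far}, outside an event of probability $Ce^{-J^c}$, no event $\cB_k(\xi_j,m)$ with $2^k>\sqrt J$, $1\leq j\leq J$, and $0\leq m\leq DJ^2$ occurs. Off these two exceptional events, any admissible sequence has at most $\sum_{k\geq0}J/(4(k+1)^2)<J/2$ indices in $[1,J]$ which are not good.
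\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ballistic}]
Define
\[
\mu(\xi,t)=\inf_{x\in\R^d}\big(u(x,t)+a|x-\xi|^2\big),\qquad m_j(t)=\lfloor\mu(\xi_j,t)/G\rfloor .
\]
Thus $m_j(t)$ is the largest $m$ with $P_{\xi_j,m}\leq u(\cdot,t)$. It is nonnegative and nondecreasing in $t$. Since $\mu(\xi,t)-a|\xi|^2$ is concave in $\xi$, the second differences of $(m_j(t))$ are at most $32R^2/L^2+2\leq D$.

Suppose that $\inf_{B_1}u(\cdot,t)\leq GJ^2$. For $s\leq t$ and $|j|\leq2J$,
\[
m_j(s)\leq J^2+(9RJ/L)^2\leq DJ^2,
\]
so $(m_j(s))$ is admissible. On the event of Lemma \ref{lem:count}, Lemma \ref{lem:lift} shows that $\sum_{j=1}^Jm_j(s)$ increases by at least $J/2$ over each interval of length $T'$ in $[0,t]$. This sum is at most $DJ^3$, so $t<(2DJ^2+1)T'$. We conclude that
\[
\P_\rho\Big[\inf_{B_1}u(\cdot,3DJ^2T')\leq GJ^2\Big]\leq Ce^{-J^c}.
\]
Given a large $t$, take the largest power of four $J$ with $3DJ^2T'\leq t$, so that $J^2\geq t/(48DT')$. Use monotonicity in time and cover $\bar B_t$ by $Ct^d$ unit balls. This gives \eqref{eq:ballistic} with $v=G/(48DT')$.
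\end{proof}

\subsection{Proof of Theorem \ref{thm:main}, parts (1) and (2)}
The function $F_c$ is nondecreasing, and it is positive by Lemma \ref{lem:lower}. Part (1) follows from its definition, Proposition \ref{prop:least}, and horizontal translation invariance.

To see that $F_c(\rho)$ is finite, take $\delta=1$ and fix a large $L\geq L_0$. On $\cG_L$ we have $f\leq CK$ for $|z|\leq L^4$. If $F\geq CK+F_0(\rho)+4$ and $|p|\leq K$, then
\[
p\cdot x+\frac t2\Big(1-\frac{|x|^2}{L^2}\Big),\qquad0\leq t\leq2L,
\]
is a subsolution for the flow from $p\cdot x$ in $B_L$. So $\cT_F(L,p)$ fails on $\cG_L$, and \eqref{eq:rare} holds. By Proposition \ref{prop:ballistic}, such an $F$ is not pinning.

Now let $F>F_c(\rho+)$. Choose $\rho<\rho'<\rho''$ with $F_c(\rho'')<F$, and put $\delta=(F-F_c(\rho''))/5$. By Lemma \ref{lem:lower},
\[
F\geq F_0(\rho')+5\delta\geq F_0(\rho)+5\delta.
\]
Suppose that \eqref{eq:rare} fails for arbitrarily large $L$. By Lemma \ref{lem:flat}, $\P_{\rho'}[\cS_{F-2\delta}(L,p)]\to1$ along a sequence. By Proposition \ref{prop:pin}, $F_c(\rho'')\geq F-2\delta$, contrary to the choice of $\delta$. So \eqref{eq:rare} holds for all large $L$, and Proposition \ref{prop:ballistic} gives \eqref{eq:ballistic}. The almost sure statement follows from the Borel--Cantelli lemma at integer times and monotonicity in $t$. \qed

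\section{Continuity in the maximum model}\label{sec:continuity}

In the maximum model, moving every obstacle slightly changes $f$ uniformly slightly. This lets us exchange intensity for force.

\begin{proof}[Proof of Theorem \ref{thm:main}, part (3)]
A barrier $b\geq2$ on $\R^d$ is touched from below by paraboloids of arbitrarily small opening. Hence every pinning force is at most $M$.

Let $\beta>1$, let $\Pi$ have intensity $\beta^d\rho$, and let $b\geq2$ be an $F$-barrier for $\Pi$ on $\R^d$, where $0\leq F\leq M$. The dilation $(x,y)\mapsto(\beta x,y)$ takes $\Pi$ to a Poisson process $\Pi'$ of intensity $\rho$. Considering an obstacle which attains the maximum defining $f_\Pi(x,y)$, we find
\[
f_{\Pi'}(\beta x,y)\geq f_\Pi(x,y)-\operatorname{Lip}(\varphi)(\beta-1).
\]
The dilation multiplies $\cL$ by $\beta^{-2}$, and $\beta^{-2}(f_\Pi-F)\leq f_\Pi-F+2M(\beta-1)$. So $b(\cdot/\beta)$ is a barrier for $\Pi'$ at force $F-C(\beta-1)$, where $C=2M+\operatorname{Lip}(\varphi)$. It has the same value at the origin. Therefore
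\[
F_c(\rho)\leq F_c(\beta^d\rho)\leq F_c(\rho)+C(\beta-1),
\]
and $F_c$ is locally Lipschitz.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

\subsection{Negative $\lambda$}
When $\lambda<0$, the wall of a steep funnel needs no obstacles. Given $F$ and $\delta\in(0,1)$, choose $\sigma>0$ with $|\lambda|\sigma^2>F+1$ and let
\[
\Psi_j(x)=j+\sigma\sqrt{(d\sigma/\delta)^2+|x|^2}.
\]
Then $\cL\Psi_j\leq\delta$ everywhere, and $\cL\Psi_j+F\leq0$ outside a ball. So $\Psi_j$ is an $F$-barrier once $f\geq F+\delta$ on a bounded piece of its graph. Almost surely this happens for some $j\geq2$, always in the additive model and whenever $F+\delta<M$ in the maximum model. Hence the additive model is pinned at every force. The maximum model is pinned for $F<M$, while $u\geq(F-M)t$ for $F>M$.

\subsection{Exceptional intensities}
We expect that $F_c$ is continuous in the additive model too. The argument of Section \ref{sec:continuity} fails there because the error from a dilation is proportional to the number of overlapping obstacles, which is unbounded. Theorem \ref{thm:main} also says nothing about the critical force itself.

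\subsection{Other media}
Bounded strengths were needed in Lemma \ref{lem:sharp}, where each of the discretized obstacle types must have probability at least $K^{-C}$. Symmetry about the vertical axis was used only to build the funnel in Proposition \ref{prop:pin}. Without it, the slopes which can be pinned need not surround the origin. It would be interesting to know which sets of pinned slopes are enough to stop a horizontal interface.

\end{document}
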